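\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand\bR{\mathbb{R}}
\newcommand\bC{\mathbb{C}}
\newcommand\bZ{\mathbb{Z}}
\newcommand\SI{\mathbb{S}}
\newcommand\RP{\mathbb{RP}}
\newcommand\dev{\mathbf{dev}}
\newcommand\GL{\mathsf{GL}}
\newcommand\SL{\mathsf{SL}}
\newcommand\PGL{\mathsf{PGL}}
\newcommand\SO{\mathsf{SO}}
\newcommand\Ort{\mathsf{O}}
\newcommand\PU{\mathsf{PU}}
\newcommand\Sp{\mathsf{Sp}}
\newcommand\eps{\varepsilon}
\newcommand\mf{\mathfrak}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[An aspherical $3$-manifold without projective structures]
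{The nonexistence of real projective and other locally homogeneous structures on a closed aspherical $3$-manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every closed surface has a real projective structure, and each of Thurston's eight geometries has a projective model. It has long been asked whether every closed irreducible $3$-manifold is real projective. We show that the answer is no. The example is a Haken manifold glued from the trefoil exterior and the orientable interval bundle over the Klein bottle. We also show that this manifold has no $(G,X)$-structure for any connected Lie group $G$ and any homogeneous space $X$ of $G$. The proof compares the eigenvalues of the holonomy at the ends of the two pieces, which classifies the representations of dimension at most four. A Stiefel--Whitney class on the Klein bottle then forces every holonomy group to be bounded.
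\end{abstract}

\maketitle

\section{Introduction}

\subsection{Preliminary definitions.}

\subsubsection{Locally homogeneous structures.}\label{sub:GX}
Let a Lie group $G$ act transitively on a connected manifold $X$. A \emph{$(G,X)$-structure} on a connected manifold $N$ is an atlas with values in $X$ whose transition maps are locally given by elements of $G$. Dividing $G$ by the kernel of the action if necessary, we obtain from it
\begin{itemize}
\item a \emph{holonomy homomorphism} $h:\pi_1(N)\to G$, and
\item an $h$-equivariant local diffeomorphism $\dev:\tilde N\to X$ on the universal cover.
\end{itemize}
More generally, we call any equivariant submersion $\dev:\tilde N\to X$ with $\dim X\geq 1$ a \emph{developing submersion}. These are the developing maps of transversely homogeneous foliations of $N$ (see \cite{Blu}). The bundle $\dev^*TX$ descends to a bundle $\nu$ on $N$, called the \emph{normal bundle}.

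A \emph{real projective structure} on a $3$-manifold is a $(\PGL(4,\bR),\RP^3)$-structure. No convexity is assumed. Since $\tilde N$ is simply connected, a developing submersion to $\RP^q$ lifts to the sphere $\SI^q$ of rays in $\bR^{q+1}$. The lift is equivariant for a unique homomorphism to the group $\SL_\pm(q+1,\bR)$ of matrices of determinant $\pm1$.

\subsubsection{The manifold $M$.}
The exterior of the trefoil knot has fundamental group
\[B=\langle \sigma_1,\sigma_2 \mid \sigma_1\sigma_2\sigma_1=\sigma_2\sigma_1\sigma_2\rangle .\]
Its interior has one end. The end fundamental group is free abelian on the meridian $m=\sigma_1$ and the fiber $f=(\sigma_1\sigma_2)^3$, and $f$ is central in $B$.

Let $K$ be the Klein bottle, with $\pi_1(K)=\langle a,b\mid aba^{-1}=b^{-1}\rangle$. The interval bundle over $K$ with orientable total space has a torus boundary, whose group is generated by $a^2$ and $b$.

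We define $M$ by gluing these two manifolds along their boundaries so that
\begin{equation}\label{eqn:glue}
m=a^2,\qquad f=a^2b .
\end{equation}
We write $\Gamma=\pi_1(M)$, and we regard $K\subset M$ as the zero section.

\subsubsection{Three types of representations.}
Let $h$ be a homomorphism from $\Gamma$ to a Lie group.
\begin{description}
\item[Bounded] The image of $h$ has compact closure.
\item[Involutive] We have $h(b)^2=1$.
\item[Exceptional] The group is $\GL(4,\bC)$, and the eigenvalues of $h(m)$ can be listed as $x,x,y,z$ with $y\neq z$ and $yz=-x^2$.
\end{description}
The types are not mutually exclusive.

\subsection{Main results.}

\begin{theorem}\label{thm:proj}
The manifold $M$ is closed, orientable, Haken and aspherical, and it has no real projective structure.
\end{theorem}

The conclusion is not special to projective geometry.

\begin{theorem}\label{thm:main}
Let $G$ be a connected Lie group acting transitively on a manifold $X$. Then $M$ has no $(G,X)$-structure. More generally, there is no developing submersion $\tilde M\to X$.
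\end{theorem}

For instance, $M$ has no affine structure, no flat conformal structure and no spherical CR structure. Both theorems rest on the following classification, in which the representations need not be semisimple.

\begin{theorem}\label{thm:reps}
For $n\leq 4$, every homomorphism $\Gamma\to\GL(n,\bC)$ is bounded, involutive or exceptional.
\end{theorem}

The method also gives infinitely many closed $3$-manifolds that are not projective.

\begin{corollary}\label{cor:sums}
Let $N$ be $M$ or a spherical space form other than $\SI^3$. For every $k\geq1$, the connected sum of $N$ with $k$ copies of $\RP^3$ has no real projective structure.
\end{corollary}

\begin{remark}
In Theorem \ref{thm:main}, connectedness ensures that the holonomy acts on the Lie algebra of $G$ by inner automorphisms. We do not prove that theorem for all disconnected groups. For example, we do not treat atlases in the CR sphere with anti-CR transition maps. Theorem \ref{thm:proj} and Corollary \ref{cor:sums} concern the full group $\PGL(4,\bR)$. We make no claim about finite covers of $M$.
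\end{remark}

\subsubsection{Some motivations.}
Locally homogeneous structures were introduced by Ehresmann \cite{Ehr}. In dimension two, projective geometry alone suffices for all closed manifolds. In dimension three, one may hope for a similar geometry, or at least that each closed manifold carries some geometry without being cut into pieces.

Individual geometries are known to fail. Goldman \cite{Gol} found closed $3$-manifolds with no flat conformal structure, and others with no spherical CR structure. These examples have Thurston geometries. Kapovich \cite{Kap} studied flat conformal structures on graph manifolds and their finite covers.

Projective geometry is a stronger candidate. It contains all eight Thurston geometries up to index two \cite{Mol}, and it occurs on manifolds with nontrivial torus decompositions \cite{Ben4,BDL}. The question whether all irreducible, or all Haken, $3$-manifolds are real projective is recorded in the introduction of \cite{ChoiDec}.

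Cooper and Goldman \cite{CG} proved that $\RP^3\#\RP^3$ is not projective, and they note that this also follows from Benoist's work \cite{BenTores}. To our knowledge, this was the only closed $3$-manifold known not to be projective. It is reducible, and it has the geometry $\SI^2\times\bR$. For examples in higher dimensions, see Choi \cite{ChoiSum} and Ruffoni \cite{Ruf}. Ruffoni's examples also make use of the second Stiefel--Whitney class, as an obstruction to immersions.

Our starting point is Choi's study \cite{ChoiEnds} of the ends of real projective orbifolds through the eigenvalues of their holonomy. Here we ask which eigenvalues are possible when two ends are joined. The idea of gluing Seifert manifolds so that few representations survive is due to Motegi \cite{Mot}, who treated $\SL(2,\bC)$. Button \cite{But} used graph manifolds to rule out faithful representations of dimension four. A holonomy homomorphism can be far from faithful, so we need to control all representations. Our group does have unbounded representations in $\SL(4,\bR)$ (Example \ref{exmp:unb}), and these must be excluded by topology.

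\subsection{Outline.}
In Part I, Section \ref{sec:prelim} collects facts about $M$ and $B$. Section \ref{sec:inv} studies involutive representations and their Stiefel--Whitney classes.

In Part II, we prove Theorem \ref{thm:reps}. Section \ref{sec:weights} introduces the weights of the end holonomy, on which $a$ acts as an involution. Sections \ref{sec:fixed} and \ref{sec:moving} treat the cases where this involution is trivial and nontrivial.

In Part III, Section \ref{sec:proj} proves Theorem \ref{thm:proj} and Corollary \ref{cor:sums}. Section \ref{sec:main} proves Theorem \ref{thm:main} by excluding a short list of model geometries. Appendix \ref{app:red} reduces an arbitrary pair $(G,X)$ to this list.

\part{Preliminaries and the involutive representations}

\section{Preliminaries}\label{sec:prelim}

When a homomorphism is fixed, we often use the same letter for a group element and its image.

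\subsection{The topology of $M$}

\begin{lemma}\label{lem:top}
The following hold.
\begin{itemize}
\item[(i)] $M$ is closed, orientable, Haken and aspherical, and $H_1(M;\bZ)\cong\bZ/20$.
\item[(ii)] Every homomorphism $\Gamma\to\PGL(n,\bC)$ lifts to $\GL(n,\bC)$.
\item[(iii)] The normal bundle of any developing submersion of $M$ has $w_2(\nu)=0$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) Both pieces are orientable and irreducible with incompressible boundary. Hence $M$ is orientable and Haken, and so it is aspherical. In homology we have $\sigma_1=\sigma_2=2a$ and $f=12a$, so $b=10a$. The remaining relation is $2b=0$.

(ii) By (i) and Poincar\'e duality, $H_2(\Gamma;\bZ)=H^1(M;\bZ)=0$. Since $\bC^*$ is divisible, the obstruction group $H^2(\Gamma;\bC^*)$ vanishes.

(iii) The bundle $\nu$ is a quotient of $TM$, and $TM$ is trivial because $M$ is an orientable $3$-manifold. Only the case of rank two needs an argument. Then $\nu\oplus L$ is trivial for a line bundle $L$, and $w_2(\nu)=w_1(L)^2$. By (i), $w_1(L)$ lifts to $H^1(M;\bZ/4)$. Hence its Bockstein, which equals its square, is zero.
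\end{proof}

\subsection{The small modules of the trefoil group}

All modules are finite-dimensional over $\bC$. The elements $u=\sigma_1\sigma_2\sigma_1$ and $v=\sigma_1\sigma_2$ generate $B$, and
\[u^2=v^3=f,\qquad m=v^{-1}u .\]
Since $\sigma_2$ is conjugate to $m$, the element $m$ is not scalar on an irreducible module of dimension at least two. The formulas in (i) below are well known; see Tuba and Wenzl \cite{TW}.

\begin{lemma}\label{lem:B}
Let $S$ be a $B$-module.
\begin{itemize}
\item[(i)] If $S$ is irreducible, then $f$ acts by a scalar $F$, and
\[
F=\begin{cases}
(\det m)^6 & \text{if }\dim S=1,\\
-(\det m)^3 & \text{if }\dim S=2,\\
(\det m)^2 & \text{if }\dim S=3.
\end{cases}
\]
\item[(ii)] If all composition factors of $S$ have dimension one and $m^2$ has only one eigenvalue, then $f=m^6$ on $S$.
\item[(iii)] If $S$ is irreducible of dimension two, and the eigenvalues of $m$ are roots of unity with ratio $\pm i$, then $B$ has finite image in $\GL(S)$.
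\end{itemize}
\end{lemma}
\begin{proof}
(i) By Schur's lemma $f$ is scalar, so $u$ and $v$ are diagonalizable. We have $\det u=(\det m)^3$ and $\det v=(\det m)^2$. Dimension one is clear.

In dimension two, irreducibility shows that $u$ is not scalar. Its eigenvalues are the two square roots of $F$, so $\det u=-F$.

In dimension three, $u$ has an eigenspace of dimension at least two. If $v$ had one too, they would have a common eigenvector. Hence the eigenvalues of $v$ are the three cube roots of $F$, and $\det v=F$.

(ii) On each composition factor $v=m^2$. Thus $v=c\exp N$ with $c\in\bC^*$ and $N$ nilpotent. Then $f=c^3\exp(3N)$, so $v$ is a polynomial in $f$ and commutes with $u$. The image of $B$ is therefore abelian, which gives $\sigma_1=\sigma_2$ and $f=m^6$.

(iii) The elements $u^2$, $v^3$ and $(v^{-1}u)^4$ are scalar. So the image in $\PGL(S)$ is a quotient of the finite $(2,3,4)$-triangle group. The determinant also has finite image.
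\end{proof}

\section{The involutive representations}\label{sec:inv}

We define $s_j=\sigma_jf^{-1}$ for $j=1,2$. These elements are conjugate in $B$ and satisfy the braid relation. By \eqref{eqn:glue}, $s_1=b^{-1}$.

\begin{lemma}\label{lem:inv}
In the image of an involutive homomorphism of $\Gamma$, we have
\[s_1=b=a^{10},\qquad s_1^2=s_2^2=(s_1s_2)^3=1 .\]
In particular, the image of $\pi_1(K)$ is finite cyclic. If $s_1=s_2$ in the image, then the image of $\Gamma$ is finite.
\end{lemma}
\begin{proof}
We have $s_1=b$ and $s_1^2=s_2^2=1$. The braid relation gives $(s_1s_2)^3=1$. Since $(s_1s_2)^3=f^{-5}$ in $B$, we get $f^5=1$. Thus $a^{10}=m^5=b^5f^5=b$. If $s_1=s_2$, then $\sigma_2=\sigma_1=a^2$, and $a$ generates the image.
\end{proof}

\begin{lemma}\label{lem:w2}
Let $\pi_1(K)$ act linearly on $\bR^d$ so that $b=a^{10}$ and $b^2=1$, and let $E$ be the associated flat bundle on $K$. Then $w_2(E)=0$ if and only if the dimension of the $(-1)$-eigenspace of $b$ is divisible by $4$.
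\end{lemma}
\begin{proof}
The action factors through $\bZ/20$. Split $E=E_+\oplus E_-$ by the eigenvalues of $b$.

The quotient map $\pi_1(K)\to\pi_1(K)/\langle b\rangle=\bZ$ is induced by a map from $K$ to a circle. The bundle $E_+$ is pulled back by this map, so $w_2(E_+)=0$.

On the fiber of $E_-$ we have $a^{10}=-1$, so $a$ has no real eigenvalue. Thus $E_-$ is a sum of flat complex line bundles $L$ with $b=-1$. The first Chern class of a flat complex line bundle vanishes exactly when its holonomy is trivial on the torsion subgroup of $H_1$. This subgroup of $H_1(K;\bZ)$ is generated by $b$. So $c_1(L)$ is the nonzero element of $H^2(K;\bZ)=\bZ/2$, and its reduction $w_2(L)$ is nonzero.

Each $L$ is orientable. By the Whitney formula, $w_2(E)$ is the number of these summands modulo $2$.
\end{proof}

\begin{example}\label{exmp:unb}
Let $B$ act on $\bR^4$ through the symmetric group $S_3$, by the sum of the two-dimensional irreducible representation, the trivial character and the sign character. Then $f=1$, and $m$ is an involution with two-dimensional eigenspaces $V_\pm$. Let $a$ be the identity on $V_+$ and a complex structure $J$ on $V_-$. This defines an involutive homomorphism $\Gamma\to\SL(4,\bR)$.

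The plane $V_-$ is the sum of two lines that are orthogonal for every $S_3$-invariant inner product. If $J$ does not exchange these lines, the homomorphism is unbounded. Lemma \ref{lem:w2} shows that its flat bundle has $w_2\neq0$.
\end{example}

\part{The end holonomy and the classification of representations}

\section{The weights of the end holonomy}\label{sec:weights}

Throughout this part, $V$ is a $\Gamma$-module of dimension $n\leq4$. The end fundamental group is generated by $m$ and $b$, and $f=mb$. We write
\[V=\bigoplus_{x,t} V(x,t),\]
where $V(x,t)$ is the intersection of the generalized $x$-eigenspace of $m$ and the generalized $t$-eigenspace of $b$. The pairs $(x,t)$, counted with multiplicity $\dim V(x,t)$, are the \emph{weights} of $V$. Since $a$ commutes with $m$ and inverts $b$,
\begin{equation}\label{eqn:aV}
aV(x,t)=V(x,t^{-1}).
\end{equation}

\begin{definition}
A weight $(x,t)$ is \emph{fixed} if $t=\pm1$, and \emph{moving} otherwise.
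\end{definition}

By a \emph{factor} we mean a composition factor of $V$ as a $B$-module. The weights of $V$ are those of its factors taken together. If $f$ acts on a factor by $F$, then each weight $(x,t)$ of that factor has $xt=F$. The generalized eigenspaces $V_F$ of $f$ are $B$-submodules.

Let $N_m,N_b,N_f$ be the logarithms of the unipotent parts of $m,b,f$. Then $N_f$ commutes with $B$, and
\begin{equation}\label{eqn:N}
N_f=N_m+N_b,\qquad aN_ma^{-1}=N_m,\qquad aN_ba^{-1}=-N_b .
\end{equation}

\section{The case of fixed weights}\label{sec:fixed}

\begin{proposition}\label{prop:fixed}
If all weights of $V$ are fixed, then $V$ is involutive or exceptional.
\end{proposition}
\begin{proof}
By \eqref{eqn:aV}, each $V_F$ is $\Gamma$-invariant. It suffices to treat $V=V_F$, since an exceptional summand has dimension four. The eigenvalues of $m$ then lie in $\{F,-F\}$.

Suppose that $N_f=0$. Then $N_b=-N_m$, and \eqref{eqn:N} gives $N_b=0$. Hence $b^2=1$.

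Suppose that all factors have dimension one. By Lemma \ref{lem:B}(ii), $b=m^5$, which commutes with $a$. Again $b^2=1$.

We may now assume that $N_f\neq0$ and that some factor has dimension at least two. A nonzero power of $N_f$ has square zero. Its image is contained in its kernel and is isomorphic to the quotient by its kernel. So some factor occurs twice. Thus $n=4$, and there are two cases.

\smallskip
(i) \emph{There is a factor $S$ of dimension two, and a character that occurs twice.}
Let $x=\pm F$ be the value of the character on $m$. Lemma \ref{lem:B}(i) gives $F=x^6=F^6$. On $S$ we have $\det m=\pm F^2$ and $F=-(\det m)^3$, so $\det m=-F^2$. The eigenvalues of $m$ on $V$ are therefore $x,x,x,-x$, and $V$ is exceptional.

\smallskip
(ii) \emph{A factor $S$ of dimension two occurs twice.}
We show that this is impossible. Put $\eps=N_f$. Its image and kernel are proper nonzero submodules, so both are irreducible of dimension two. Since $\eps$ is nilpotent, they coincide. Hence $V$ is a free module of rank two over $R=\bC[\eps]/(\eps^2)$. The group $B$ acts $R$-linearly, and $V/\eps V\cong S$.

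In the rest of the proof, traces and determinants are taken over $R$. If an $R$-linear operator $T$ is not scalar modulo $\eps$, then $1$ and $T$ are linearly independent over $R$.

Apply this to $u$. Comparing $u^2=f=F(1+\eps)$ with the Cayley--Hamilton identity gives
\[F(1+\eps)=-\det u=-(\det m)^3 .\]
The eigenspaces of the semisimple part of $m$ are free $R$-modules. So $\det m=c\,(1+\tr N_m)$ with $c\in\bC^*$ and $\tr N_m\in\bC\eps$. We conclude that $\tr N_m=\eps/3$.

By \eqref{eqn:N}, the operator $N'=a\eps a^{-1}$ equals $2N_m-\eps$. It is therefore $R$-linear, and
\begin{equation}\label{eqn:trace}
(N')^2=0,\qquad \tr N'=\tfrac23\eps-2\eps=-\tfrac43\eps .
\end{equation}
The Cayley--Hamilton identity reads $(\tr N')N'=\det N'$. Since $\tr N'\neq0$, the operator $N'$ is scalar modulo $\eps$. Being nilpotent, it is zero modulo $\eps$, and so is $N_m$.

Thus $m$ is semisimple on $S$. It is not scalar there, so it has two distinct eigenvalues. Each generalized eigenspace of $m$ in $V$ is then free of rank one over $R$ and is invariant under $a$. On such a space, $a\eps a^{-1}=\lambda\eps$ for some $\lambda\in\bC$. As $a^2=m$ commutes with $\eps$, we have $\lambda=\pm1$. Hence $\tr N'\in\bZ\eps$, which contradicts \eqref{eqn:trace}.
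\end{proof}

\section{The case of moving weights}\label{sec:moving}

\begin{proposition}\label{prop:moving}
If $V$ has a moving weight, then $V$ is bounded or exceptional.
\end{proposition}
\begin{proof}
By \eqref{eqn:aV}, we can arrange the moving weights in pairs $(x,t)$, $(x,t^{-1})$, which we call \emph{partners}. Partners lie in different factors because $xt\neq xt^{-1}$. By Lemma \ref{lem:B}(i), the weight of a one-dimensional factor has the form $(x,x^5)$. Hence
\begin{equation}\label{eqn:partner}
t=x^{-5}\quad\text{if the partner of $(x,t)$ lies in a one-dimensional factor.}
\end{equation}
In particular, two partners cannot both lie in one-dimensional factors.

So there is a factor $S$ of dimension two or three with a moving weight $(x,t)$. Put $F=xt$. Any fixed weight of $S$ has the form $(\delta F,\delta)$ with $\delta=\pm1$.

\smallskip
(i) \emph{$S$ has dimension three.}
The only other factor has dimension one. So the other two weights of $S$ are fixed, and $F=x^{-4}$ by \eqref{eqn:partner}. Lemma \ref{lem:B}(i) gives $F=F^4x^2$. Hence $x^{10}=1$ and $t^2=1$, a contradiction.

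\smallskip
(ii) \emph{$S$ has dimension two, and its other weight $(\delta F,\delta)$ is fixed.}
Lemma \ref{lem:B}(i) gives $F=-\delta F^3x^3$, that is,
\[t^2x^5=-\delta .\]
If \eqref{eqn:partner} applied, we would get $t=-\delta$, which is false. So the partner lies in a second two-dimensional factor $S'$. The other weight of $S'$ has no possible partner, so it is fixed, with some sign $\delta'$. As before $t^{-2}x^5=-\delta'$, and so $t^4=\delta\delta'$. The eigenvalues of $m$ are
\[x,\quad x,\quad \delta xt,\quad \delta'xt^{-1}.\]

If $\delta\delta'=-1$, the last two have product $-x^2$. They are distinct because $t^4=-1$. So $V$ is exceptional.

If $\delta\delta'=1$, then $t=\pm i$ and $x^5=\delta$. The scalars by which $f$ acts on $S$ and $S'$ differ, so $V=S\oplus S'$ as a $B$-module. By Lemma \ref{lem:B}(iii), $B$ has finite image. We return to this case at the end.

\smallskip
(iii) \emph{$S$ has dimension two, and its other weight $(y,s)$ is moving.}
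Suppose that both partners lie in one two-dimensional factor. Then $m$ has determinant $xy$ on that factor, so $f$ acts on it by $F$. This contradicts $xt^{-1}\neq F$.

So the partners lie in two one-dimensional factors. By \eqref{eqn:partner} and Lemma \ref{lem:B}(i),
\[F=x^{-4}=y^{-4}=-(xy)^3 .\]
Thus $y=\omega x$ with $\omega^4=1$ and $x^{10}=-\omega$. Since $t^2=x^{-10}\neq1$, we have $\omega\neq-1$.

Suppose that $\omega=1$. Then $V=V(x,t)\oplus V(x,t^{-1})$ is the decomposition into generalized eigenspaces of $f$, and the first summand is $S$. On $S$ we have $N_f=0$, and $N_m\neq0$ because $m$ is not scalar. Conjugating by $a$ and using \eqref{eqn:N}, we get $N_b=N_m\neq0$ on the second summand. There $N_f=2N_m$. However, Lemma \ref{lem:B}(ii) gives $N_f=6N_m$ on that summand, a contradiction.

Hence $\omega=\pm i$. The element $f$ acts on the three factors by the distinct scalars $F$, $x^6$ and $y^6=-x^6$. So $V$ is the direct sum of its factors. As $x$ and $y$ are roots of unity, Lemma \ref{lem:B}(iii) shows that $B$ has finite image.

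\smallskip
It remains to prove boundedness in the last cases of (ii) and (iii). In both, the four weights are distinct. Choose a $B$-invariant Hermitian inner product for which the summands are orthogonal. The four weight lines are then orthogonal, and $a$ permutes them. Since $a^2=m$ is unitary, $a$ is unitary on each line that it preserves.

Every summand other than $S$ contains exactly one moving weight line, and this line is the image under $a$ of a line in $S$. Rescale the inner product on each such summand so that this map of lines is an isometry. The map back is an isometry too, again because $a^2$ is unitary. Now $a$ and $B$ are unitary, and so is $\Gamma$.
\end{proof}

Propositions \ref{prop:fixed} and \ref{prop:moving} prove Theorem \ref{thm:reps}. The exceptional type does not arise for the groups that we need.

\begin{corollary}\label{cor:dich}
A homomorphism from $\Gamma$ to $\GL(n,\bR)$ with $n\leq4$, to $\PGL(3,\bC)$, or to $\Ort(5,\bC)$ is bounded or involutive.
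\end{corollary}
\begin{proof}
Suppose that a real representation is exceptional. Then $-x^4=\det m=(\det a)^2>0$, so $x$ is not real. Hence $\bar x$ is another eigenvalue of multiplicity two. This forces $y=z$, a contradiction.

For $\PGL(3,\bC)$, we lift by Lemma \ref{lem:top}(ii) and apply Theorem \ref{thm:reps}.

Finally, $\Ort(5,\bC)=\{\pm1\}\times\SO(5,\bC)$, and it suffices to consider the second factor. It is isomorphic to $\Sp(4,\bC)/\{\pm1\}\subset\PGL(4,\bC)$. A lift takes values in $\bC^*\cdot\Sp(4,\bC)$, so the eigenvalues of $m$ form two pairs with equal products. For the list $x,x,y,z$, this means $yz=x^2$ or $y=z$. So the lift is not exceptional.
\end{proof}

\part{The nonexistence of geometric structures}

\section{The real projective case}\label{sec:proj}

\begin{proposition}\label{prop:bdd}
Let $h:\Gamma\to\SL_\pm(4,\bR)$ be a homomorphism whose flat bundle has $w_2=0$ on $K$. Then $h$ is bounded.
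\end{proposition}
\begin{proof}
By Corollary \ref{cor:dich}, we may assume that $h$ is involutive. By Lemmas \ref{lem:inv} and \ref{lem:w2}, $s_1=b=\pm1$. Its conjugate $s_2$ is then equal to it, and Lemma \ref{lem:inv} shows that the image is finite.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:proj} and Corollary \ref{cor:sums}]
Let $Y$ be $M$ or one of the connected sums in the corollary. It is closed and orientable with infinite fundamental group. Suppose that it has a real projective structure, with developing map to $\SI^3$. By orientability, the holonomy $h$ takes values in $\SL(4,\bR)$.

The developing map defines an oriented line subbundle of the flat bundle $E$ of $h$, and the quotient is isomorphic to $TY$. So $E\cong TY\oplus\bR$ is trivial, and $w_2(E)=0$.

The generator of the group of an $\RP^3$-summand maps to a matrix of determinant $1$ and square $1$. If its eigenvalues were $1,1,-1,-1$, then $w_2(E)$ would be nonzero on a projective plane in that summand. So the generator maps to $\pm1$.

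On the group of the remaining summand, $h$ is bounded. This is clear for a spherical space form, and it follows from Proposition \ref{prop:bdd} for $M$. Thus $h$ is bounded, and after a conjugation it lies in $\SO(4)$. Then $Y$ has a Riemannian metric of constant curvature $1$, so $\pi_1(Y)$ is finite. This is a contradiction. The topological assertions of Theorem \ref{thm:proj} are in Lemma \ref{lem:top}(i).
\end{proof}

For $N=\RP^3$ and $k=1$, this gives a short proof of the theorem of Cooper and Goldman \cite{CG}.

\section{The proof of Theorem \ref{thm:main}}\label{sec:main}

\begin{definition}\label{defn:models}
The \emph{model geometries} are the following pairs $(G,X)$.
\begin{description}
\item[Projective] $(\SL_\pm(q+1,\bR),\SI^q)$ for $q=1,2,3$.
\item[Conformal] $(\SO_0(q+1,1),\SI^q)$ for $q=2,3$.
\item[CR] $(\PU(2,1),\SI^3)$.
\item[Lorentzian conformal] $(\Ort(3,2),\SI^2\times\SI^1)$, acting on the null rays of $\bR^{3,2}$.
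\end{description}
\end{definition}

By Proposition \ref{prop:red}, it suffices to exclude developing submersions to these spaces.

\begin{proposition}\label{prop:modelbdd}
The holonomy of a developing submersion from $\tilde M$ to a model geometry is bounded.
\end{proposition}
\begin{proof}
Each group in Definition \ref{defn:models} is a closed subgroup of a group in Corollary \ref{cor:dich}. So we may assume that the holonomy is involutive. By Lemma \ref{lem:inv}, it suffices to prove $s_1=s_2$. The image of $\pi_1(K)$ is finite, and we conjugate it into the standard maximal compact subgroup of $G$.

Suppose first that $X=\SI^q$. The maximal compact subgroup is $\Ort(q+1)$, $\SO(q+1)$ or $\mathsf U(2)$, and it acts linearly on $\SI^q\subset\bR^{q+1}$. So $(\nu|K)\oplus\bR$ is the flat bundle associated with this linear action of $\pi_1(K)$. By Lemmas \ref{lem:top}(iii) and \ref{lem:w2}, either $b=1$, or $q=3$ and $b$ is the antipodal map.

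If $b$ is central in $G$, then $s_1=s_2$. This covers $b=1$ and the projective case. Otherwise $G$ is $\SO_0(4,1)$ or $\PU(2,1)$, and $s_1=b$ is the symmetry about a point of real or complex hyperbolic space. So is its conjugate $s_2$. The product of the symmetries about two distinct points translates along the geodesic through them and has infinite order. Since $(s_1s_2)^3=1$, we again have $s_1=s_2$.

Now let $X=\SI^2\times\SI^1$. The maximal compact subgroup is $\Ort(3)\times\Ort(2)$. We obtain flat bundles $E_3$ and $E_2$ on $K$ with
\[(\nu|K)\oplus\bR^2\cong E_3\oplus E_2 .\]
The developing submersion gives a nowhere zero section of $E_2$, so $w_2(E_2)=0$. By Lemma \ref{lem:w2}, $b$ is trivial on $\bR^2$. The same lemma, applied to $E_3\oplus E_2$, shows that the $(-1)$-eigenspace of $b$ in $\bR^3$ has dimension divisible by $4$. Hence $b=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
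Suppose that a developing submersion exists. By Proposition \ref{prop:red}, there is one to a model geometry $(G,X)$. By Proposition \ref{prop:modelbdd}, its holonomy preserves a Riemannian metric on $X$.

Suppose that $\dim X\geq2$. Choose a metric on $M$ for which $\dev$ is a Riemannian submersion. A Riemannian submersion from a complete manifold to a connected manifold is a fiber bundle (Hermann \cite{Her}). The fibers of $\dev$ have dimension at most one, so $\pi_3(\tilde M)\to\pi_3(X)$ is onto. But $\tilde M$ is contractible, while $\SI^2$, $\SI^3$ and $\SI^2\times\SI^1$ all have nonzero $\pi_3$. This is a contradiction.

Suppose that $X=\SI^1$. Then $\dev$ lifts to a submersion $\theta:\tilde M\to\bR$, equivariant for an isometric action of $\Gamma$ on $\bR$. The element $\sigma_1=a^2$ acts by a translation, and so does its conjugate $\sigma_2$. They commute, so the braid relation makes them equal. The image of $\Gamma$ is therefore generated by $a$, and it is finite by Lemma \ref{lem:top}(i). It fixes a point, which we take to be $0$. Then $|\theta|$ descends to $M$ and has a positive maximum. This gives a critical point of $\theta$, a contradiction.
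\end{proof}

\appendix

\section{The reduction to the model geometries}\label{app:red}

The following is a form of Lie's classification of primitive actions in low dimensions. We include a proof that keeps track of equivariance.

\begin{proposition}\label{prop:red}
Let $N$ be a connected $3$-manifold and let $G$ be a connected Lie group acting transitively on $X$. If there is a developing submersion $\tilde N\to X$, then there is one to a model geometry.
\end{proposition}
\begin{proof}
We use two observations. First, a developing submersion remains one after composition with an equivariant map of homogeneous spaces. Second, an invariant transversely projective foliation of codimension $q\geq1$ on $X$ pulls back to such a foliation on $N$. Developing it gives a developing submersion to $\RP^q$, and hence to $\SI^q$ by Section \ref{sub:GX}. In particular, we are done if $X$ has dimension at least two and carries an invariant pseudo-Riemannian metric of constant curvature, since such a metric is projectively flat.

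Let $\mf g$ be the Lie algebra of $G$ and let $\mf h_p$ be the stabilizer algebra of $p\in X$. Call an ideal $\mf a$ \emph{transitive} if $\mf a+\mf h_p=\mf g$. This does not depend on $p$. Choose $\mf a$ maximal among the ideals that are not transitive. Its orbits form a $G$-invariant foliation of $X$, of codimension $q$ with $1\leq q\leq3$. The algebra $\bar{\mf g}=\mf g/\mf a$ acts transitively on the local leaf spaces, with stabilizers $\bar{\mf h}_p=(\mf h_p+\mf a)/\mf a$. Every nonzero ideal of $\bar{\mf g}$ is transitive on them.

\smallskip
(i) Suppose that $\bar{\mf g}$ has a nonzero abelian ideal $\mf n$. Then $\mf n\cap\bar{\mf h}_p$ is normalized by $\mf n+\bar{\mf h}_p=\bar{\mf g}$. It is an ideal that is not transitive, so it is zero. A basis of $\mf n$ therefore gives a commuting frame on each local leaf space, and $G$ transforms this frame by constant matrices. So the foliation has an invariant transverse affine structure, and we are done.

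\smallskip
(ii) Otherwise $\bar{\mf g}$ is semisimple. Choose a simple ideal $\mf s$. Since $G$ is connected, it acts on $\mf s$ through a surjection onto the connected adjoint group $S$ of $\mf s$. The subalgebra $\mf k_p=\mf s\cap\bar{\mf h}_p$ has codimension $q$ in $\mf s$.

If $\mf k_p=0$, then $\dim\mf s=q=\dim X=3$. The Killing form gives a $G$-invariant metric on $X$. It is locally a bi-invariant metric on a three-dimensional simple group, so it has constant curvature, and we are done.

If $\mf k_p\neq0$, then $p\mapsto\mf k_p$ maps $X$ equivariantly onto $S/P$, where $P$ is the normalizer of one $\mf k_p$. We have $\dim P>0$. Also $d=\dim S/P$ satisfies $1\leq d\leq3$, because $\mf k_p$ is not an ideal. The group $P$ is the intersection of $S$ with an algebraic group $\mathbf P$ defined over $\bR$, namely the algebraic normalizer.

Suppose that $\mathbf P$ is reductive. Then the Killing form is nondegenerate on the Lie algebra of $P$, and it induces an invariant pseudo-Riemannian metric on $S/P$. The action of $S$ is effective, so $\dim S\leq d(d+1)/2$. A simple algebra of dimension at most $6$ has dimension $3$ or $6$. Since $\dim P>0$, the pair $(\dim S,d)$ is $(3,2)$ or $(6,3)$. The isometry group thus has the largest possible dimension, so the curvature is constant, and we are done.

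Suppose that $\mathbf P$ is not reductive. By the theorem of Borel and Tits \cite{BT}, the normalizer of a nontrivial unipotent $\bR$-subgroup of a semisimple group lies in a proper parabolic $\bR$-subgroup. We apply this to the unipotent radical of $\mathbf P$. Then $S/P$ maps onto a flag manifold $S/Q$ of dimension at most three, with $Q$ a maximal parabolic subgroup.

A maximal compact subgroup of $S$ acts effectively on $S/Q$, so it has dimension at most $6$. By the classification of real simple Lie algebras \cite[Chapter X]{Hel}, $\mf s$ is one of
\[\mf{sl}(2,\bR),\ \mf{sl}(3,\bR),\ \mf{sl}(4,\bR),\ \mf{so}(3,1),\ \mf{so}(4,1),\ \mf{su}(2,1),\ \mf{so}(3,2),\]
or the split form of $\mf g_2$. The flag manifolds of the last have dimension at least five. For the others, $S/Q$ is as follows.
\begin{itemize}
\item For $\mf{sl}(k+1,\bR)$, it is $\RP^k$ or its dual.
\item For $\mf{so}(3,1)$, $\mf{so}(4,1)$ and $\mf{su}(2,1)$, it is the conformal or CR sphere.
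\item For $\mf{so}(3,2)\cong\mf{sp}(4,\bR)$, it is $\RP^3$ or the space of null lines in $\bR^{3,2}$.
\end{itemize}
Lifting from lines to rays as in Section \ref{sub:GX}, we obtain a model geometry in each case.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BDL} S. Ballas, J. Danciger, and G.-S. Lee, `Convex projective structures on nonhyperbolic three-manifolds', {\em Geom. Topol.} 22 (2018), 1593--1646.

\bibitem{BenTores} Y. Benoist, `Tores affines', in {\em Crystallographic groups and their generalizations}, Contemp. Math. 262, Amer. Math. Soc., 2000.

\bibitem{Ben4} Y. Benoist, `Convexes divisibles IV: Structure du bord en dimension 3', {\em Invent. Math.} 164 (2006), 249--278.

\bibitem{Blu} R. Blumenthal, `Transversely homogeneous foliations', {\em Ann. Inst. Fourier} 29 (1979), 143--158.

\bibitem{BT} A. Borel and J. Tits, `\'El\'ements unipotents et sous-groupes paraboliques de groupes r\'eductifs. I', {\em Invent. Math.} 12 (1971), 95--104.

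\bibitem{But} J. O. Button, `A 3-manifold group which is not four dimensional linear', {\em J. Pure Appl. Algebra} 218 (2014), 1604--1619.

\bibitem{ChoiDec} S. Choi, `Canonical decomposition of manifolds with flat real projective structure into $(n-1)$-convex manifolds and concave affine manifolds', arXiv:math/9804110.

\bibitem{ChoiEnds} S. Choi, `The classification of radial and totally geodesic ends of properly convex real projective orbifolds', arXiv:1304.1605.

\bibitem{ChoiSum} S. Choi, `$\mathbf{RP}^n\#\mathbf{RP}^n$ and some others admit no real projective structure', arXiv:2209.02924.

\bibitem{CG} D. Cooper and W. Goldman, `A 3-manifold with no real projective structure', {\em Ann. Fac. Sci. Toulouse Math.} 24 (2015), 1219--1238.

\bibitem{Ehr} C. Ehresmann, `Sur les espaces localement homog\`enes', {\em Enseign. Math.} 35 (1936), 317--333.

\bibitem{Gol} W. Goldman, `Conformally flat manifolds with nilpotent holonomy and the uniformization problem for 3-manifolds', {\em Trans. Amer. Math. Soc.} 278 (1983), 573--583.

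\bibitem{Hel} S. Helgason, {\em Differential geometry, Lie groups, and symmetric spaces}, Academic Press, 1978.

\bibitem{Her} R. Hermann, `A sufficient condition that a mapping of Riemannian manifolds be a fibre bundle', {\em Proc. Amer. Math. Soc.} 11 (1960), 236--242.

\bibitem{Kap} M. Kapovich, `Flat conformal structures on 3-manifolds, I: The existence problem', {\em J. Differential Geom.} 38 (1993), 191--215.

\bibitem{Mol} E. Moln\'ar, `The projective interpretation of the eight 3-dimensional homogeneous geometries', {\em Beitr\"age Algebra Geom.} 38 (1997), 261--288.

\bibitem{Mot} K. Motegi, `Haken manifolds and representations of their fundamental groups in $\mathrm{SL}(2,\mathbb C)$', {\em Topology Appl.} 29 (1988), 207--212.

\bibitem{Ruf} L. Ruffoni, `Manifolds without real projective or flat conformal structures', arXiv:2206.07206.

\bibitem{TW} I. Tuba and H. Wenzl, `Representations of the braid group $B_3$ and of $\mathrm{SL}(2,\mathbb Z)$', {\em Pacific J. Math.} 197 (2001), 491--510.

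\end{thebibliography}

\end{document}
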